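# Uniqueness of tangent cones for soap films in ℝ⁴, and for two-dimensional soap films in every codimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every three-dimensional Almgren minimal set, and every minimizing bubble cluster, in $\mathbb R^4$ has a unique tangent cone at each point and is locally $C^1$-diffeomorphic to it. The same holds for two-dimensional almost minimal sets in any $\mathbb R^N$, without David's full length hypothesis. The proof uses no classification or integrability of cones. Its main step is a Łojasiewicz–Simon inequality for links with triple junctions and tetrahedral points.

## 1. Introduction

A relatively closed subset $M$ of an open set $U\subset\mathbb R^N$ is an $n$-dimensional *almost minimal set*, with constants $\Lambda\ge0$ and $\beta>0$, if $\mathcal H^n\llcorner M$ is locally finite with support $M$ and
$$\mathcal H^n(M\cap B)\le \mathcal H^n(\varphi(M)\cap B)+\Lambda r^{n+\beta}.$$
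Here $B\subset U$ is any closed ball, $r$ is its radius, and $\varphi$ is any Lipschitz map with $\varphi(B)\subset B$ and $\varphi=\mathrm{id}$ off $B$. The set is *minimal* if $\Lambda=0$. This is Almgren's model of soap films [Am]. Let $Y\subset\mathbb R^2$ be three rays at $120^\circ$, and let $T\subset\mathbb R^3$ be the cone over the edges of a regular tetrahedron.

### Previous results

- For $n=2$ and $N=3$, Taylor [T] classified the tangent cones, proved that they are unique, and proved local $C^{1,\alpha}$ equivalence to them.
- For $n=2$ and $N\ge4$, David proved local bi-Hölder equivalence [D1]. He proved uniqueness and $C^{1,\alpha}$ equivalence when a tangent cone has the "full length" property [D2, Theorem 1.15]. The general case was left open; see [HLZ] for a recent account.
- Simon [S2] proved regularity near $Y\times\mathbb R^{n-1}$. Colombo, Edelen and Spolaor [CES] treated integrable two-dimensional polyhedral cones, and their products with $\mathbb R^m$ under a no-holes condition. For clusters and size minimizers this covers $T\times\mathbb R^{n-2}$. White [W] had announced related results. In $\mathbb R^4$, the results of [CES] leave the points whose tangent cones have no translation symmetry. Such cones exist [B, LM] and are not classified.
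- For multiplicity-one cones with smooth link, uniqueness without integrability is Simon's theorem [S1]; see [ESV] for almost minimizing currents. For singular links there are results for special families, for example [S2, Sz, Li]. Székelyhidi [Sz] points out the lack of a Łojasiewicz–Simon inequality for singular links.

### New results

We consider three classes of objects $M$:

**(a)** three-dimensional almost minimal sets in $\mathbb R^4$ with bounded generalized mean curvature;

**(b)** two-dimensional almost minimal sets in $\mathbb R^N$;

**(c)** integral $n$-varifolds in $\mathbb R^N$, $n\ge2$, with bounded generalized mean curvature.

Class (a) contains all three-dimensional minimal sets in $\mathbb R^4$ and the boundaries of all minimizing clusters in $\mathbb R^4$ [CES, §3].

**Theorem 1.** *Let $M$ belong to one of these classes and let $0$ be any point of its support. In case (c) only, assume that some tangent cone at $0$ has, at each of its nonzero points, a tangent cone that is a plane or a copy of $Y\times\mathbb R^{n-1}$, with multiplicity one. Then:*

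1. *$M$ has a unique tangent cone $\mathbf C$ at $0$.*
2. *There is a $C^1$ diffeomorphism $\Psi$ between neighbourhoods of $0$, with $\Psi(0)=0$ and $D\Psi(0)=I$, that maps $M$ onto $\mathbf C$.*
3. *For some $\gamma>0$, the Hausdorff distance between $M$ and $\mathbf C$ in $B_r$ is $O(r|\log r|^{-\gamma})$.*

**Theorem 2.** *Let $(n,N)=(3,4)$, or let $n=2$. Every nonempty $n$-dimensional minimal set in all of $\mathbb R^N$ has a unique tangent cone at infinity. The densities of $n$-dimensional minimal cones in $\mathbb R^N$ form a finite set.*

We do not claim a power rate of convergence, nor that every cone has the full length property.

### Method

We start from two ideas in Garcke and Gößwein's proof of the stability of double bubbles under surface diffusion [GG]. First, the tangential motion forced by a triple junction is made a *local* function of the normal motion, by identifying the three sheets. Second, the angle condition is treated as part of the gradient of area rather than as a constraint. See also [PP] for planar networks.

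Tetrahedral points need further work. The link is only known to be $C^{1,\mu}$ there, and the Jacobi operator has homogeneous solutions of degree one, which is the critical degree for Lipschitz estimates. We remove these solutions by a nonlinear family of rotations. We also prove the inequality in a weak form that applies to Lipschitz surfaces and tolerates the error in almost minimality.

## 2. Charts

The *models* are $\mathbb R^n$, $Y\times\mathbb R^{n-1}$ and, in class (a), $T\times\mathbb R$. Each is a finite disjoint union of relatively open convex strata. A *chart* for $M$ is a $C^1$ diffeomorphism $\Phi$ defined on an open set $B$ such that $M\cap B=\Phi^{-1}(\mathbf K)$, with multiplicity one, for a model $\mathbf K$.

A sequence $M_i$ in one class is *admissible* if $\beta$ is fixed and the relevant constants ($\Lambda$, the mean curvature bound) tend to zero. Convergence means convergence of area measures. By lower density bounds, it implies local Hausdorff convergence.

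We use the following standard facts [Am; D1, §§2–10; T].

- Almost minimal sets are rectifiable and locally Ahlfors regular, with uniform constants.
- Admissible sequences of such sets subconverge to minimal sets. Blow-ups, and blow-downs of entire minimal sets, are minimal cones.
- If $\mathbf K\times\mathbb R$ is minimal, then so is $\mathbf K$.
- The one-dimensional minimal cones are lines and copies of $Y$. The two-dimensional ones in $\mathbb R^3$ are planes and copies of $Y\times\mathbb R$ and $T$.

Hence, in classes (a) and (b), every tangent cone of a minimal cone at a nonzero point is a rotated model.

**Proposition 3.** *For each model $\mathbf K$ and each $\beta$ there are $\mu,r>0$ with this property. If $M_i\to\mathbf K$ in $B_1$ is admissible, then for large $i$ there are charts $\Phi_i$ for $M_i$ on $B_r$ with $\|\Phi_i-\mathrm{id}\|_{C^{1,\mu}}\to0$.*

For planes and $Y\times\mathbb R^{n-1}$ this is known. It is due to Allard [Al] and Simon [S2] in classes (a) and (c); see also [CES]. It is due to David [D1, §16; D2, §§12–13] in class (b).

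For $T\times\mathbb R$, the regularity theorem of [CES] assumes a cycle structure, which is used to exclude holes in the set of tetrahedral points. The next lemma replaces that assumption. It adapts an idea of Liang [Lg], which Caselli and Lihn [CL] recently completed in $\mathbb R^3$.

**Lemma 4.** *Let $M_i\to\mathbf K=T\times\mathbb R$ in $B_1$ be admissible in class (a), and let $0<\delta<1/4$. For large $i$, each disc $\overline B{}^3_\delta\times\{y\}$ with $|y|\le\frac12$ contains a point where the density of $M_i$ is at least the density $\Theta_T$ of $T$.*

*Proof.* Suppose not. After translating, dilating and passing to a subsequence, $M_i\to\mathbf K$ in $B_{20}$, and $\overline B{}^3_1\times\{0\}$ contains no such point.

Choose unit vectors $e_1,\dots,e_4\in\mathbb R^3\times\{0\}$ forming a regular tetrahedron so that the components of $\mathbb R^4\setminus\mathbf K$ are
$$\Omega_a=\{z: z\cdot e_a>z\cdot e_b\text{ for all }b\ne a\}.$$
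The part of $\Omega_a\cap B_1$ outside a small neighbourhood of $\mathbf K$ lies in one component $U_a$ of $B_1\setminus M_i$.

*Step 1: the $U_a$ are distinct for large $i$.* Let $m_1\ge m_2$ be the two largest of the numbers $z\cdot e_b$. The formula $\mathfrak r(z)=z-\frac34(m_1-m_2)e_a$ on $\overline\Omega_a$ defines a Lipschitz retraction onto $\mathbf K$ with $|\mathfrak r(z)|\le3|z|$.

Fix $q$ with $|q|=\frac14$ in the open face between $\Omega_1$ and $\Omega_2$, and a small ball $B_{r_0}(q)$ meeting no other face. The fibre $\Gamma_0=\mathfrak r^{-1}(q)$ consists of the two rays from $q$ in the directions $e_1,e_2$.

Suppose $U_1=U_2$. Then there is an embedded polygonal line $\Gamma$ that misses $M_i\cap B_6$ and agrees with $\Gamma_0$ outside a compact subset of $B_1$. Polygonal arcs in a four-dimensional ball are unknotted. So there is a piecewise linear homeomorphism $\psi$, equal to the identity off $B_1$, with $\psi(\Gamma)=\Gamma_0$.

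Fix a small $\sigma>0$. Put $g(z)=z+\zeta(|z|)(\mathfrak r(z)-z)$, where $\zeta=1$ on $[0,4]$, $\zeta=0$ on $[4+\sigma,\infty)$, and $\zeta$ is affine in between. The set $g\psi(M_i\cap\overline B_4)$ is a compact subset of $(\mathbf K\setminus\{q\})\cap B_{4+o(1)}$. A Lipschitz map $h$, equal to the identity off $B_{r_0}(q)$, pushes this set radially out of $B_{r_0}(q)$.

On $M_i\cap(B_{4+\sigma}\setminus B_4)$ we have $|\mathfrak r(z)-z|\le\sigma$ for large $i$. Hence $g$ is $C$-Lipschitz on this set, with $C$ independent of $\sigma$. Apply almost minimality to $hg\psi$ in $\overline B_{15}$ and let $i\to\infty$. This gives $r_0^3\le C\sigma$, which is false for small $\sigma$.

*Step 2.* By Almgren's stratification theorem (see [S2]), only countably many points of $M_i$ have no tangent cone invariant along a line. Density is upper semicontinuous. So we can choose a disc $D=\overline B{}^3_{1/2}\times\{y_i\}$, with $y_i\to0$, such that every point of $M_i\cap D$ has a plane or a copy of $Y\times\mathbb R^2$ as a tangent cone. By the known cases of Proposition 3, each point of $D$ has a neighbourhood in which the complement of $M_i$ has at most three components.

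Put $D_a=D\cap\overline U_a$ for $a\le3$. Let $D_4$ be the intersection of $D$ with the closure of the union of all other components of $B_1\setminus M_i$. These four closed sets cover $D$ and have no common point. Therefore
$$G_i(z)=\sum_a\operatorname{dist}(z,D_a)\,e_a$$
does not vanish on $D$.

Away from the axis, $M_i$ is locally a $C^1$-small perturbation of $\mathbf K$. With Step 1, this shows that $G_i$ converges uniformly to $G(z)=\sum_a\operatorname{dist}(z,\Omega_a)e_a$ on $\overline B{}^3_{1/2}$. For $0\neq z\in\overline\Omega_a\cap\mathbb R^3$ we have $G(z)\cdot e_a<0<z\cdot e_a$. So on the boundary sphere $G$ is homotopic to $-z$ through nonvanishing maps, and has nonzero degree. Thus $G_i$ has a zero, a contradiction. ∎

*Proof of Proposition 3 for $\mathbf K=T\times\mathbb R$.* Theorem 3.1 of [CES] gives $\delta,\vartheta>0$ with the following property. Suppose that:

- $M$ has density at least $\Theta_T$ at $0$, and its mass in $B_1$ is at most $\frac32$ times that of $\mathbf K$;
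- $E:=\int_{M\cap B_1}\operatorname{dist}^2(\cdot,\mathbf K)+\delta^{-1}\|H_M\|_\infty\le\delta^2$;
- each ball $B_\delta(0,y)$ with $|y|<\frac12$ contains a point of density at least $\Theta_T$.

Then there is a rotation $q$ with $|q-I|\le CE^{1/2}$ such that the rescaled excess in $B_\vartheta$ relative to $q\mathbf K$ is at most $E/2$.

In class (a), the third hypothesis follows from the first when $E$ and $\Lambda$ are small enough. Indeed, a limit with $E,\Lambda\to0$ is a nonzero stationary integral varifold supported in $\mathbf K$. By constancy, balancing and the mass bound it equals $\mathbf K$, so Lemma 4 applies.

We may therefore iterate the decay, as in [CES], at every point $z\in M_i\cap B_{1/2}$ of density at least $\Theta_T$. The mass bound persists by monotonicity. We obtain rotations $q_z$ such that $M_i$ is within $o(1)s^{1+\mu}$ of $z+q_z\mathbf K$ in $B_s(z)$ for all $s\le\frac14$. By Lemma 4 these points form a graph over the axis. By the decay, the graph is $C^{1,\mu}$ and $q_z$ is $C^{\mu}$.

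The chart now comes from the usual Whitney construction. Let $a_z(x)$ have the first three coordinates of $q_z^{-1}(x-z)$ and the last coordinate of $x$. Consider a Whitney ball of radius $s$ for the complement of the graph, with nearest graph point $z$. The two simpler models give a map of this ball that carries $M_i$ to $\mathbf K$ and differs from $a_z$ by $o(1)s^{1+\mu}$ in the scale-invariant $C^{1,\mu}$ norm, after decreasing $\mu$. Add these maps with a partition of unity. The sum extends over the graph and is $C^{1,\mu}$-close to the identity. It is a chart because the strata of $\mathbf K$ are convex. ∎

From now on, $\mathbf C$ is a minimal cone in class (a) or (b), or a cone as in case (c) of Theorem 1. By Proposition 3 it has $C^{1,\mu}$ charts at all nonzero points.

**Corollary 5.** *Let $M_i\to\mathbf C$ be admissible in an open set $U\not\ni0$, and let $U'\Subset U$. For large $i$ there are embeddings $\Psi_i:U'\to\mathbb R^N$ with $M_i\cap U'=\Psi_i^{-1}(\mathbf C)$ and $\Psi_i\to\mathrm{id}$ in $C^1$.*

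*Proof.* It suffices to argue along subsequences. Near a point of $\mathbf C$, Proposition 3 gives charts $\Phi_i$ on a fixed small ball, bounded in $C^{1,\mu}$ together with their inverses. They subconverge in $C^1$ to a chart $\Phi$ of $\mathbf C$, and $\Phi^{-1}\Phi_i$ solves the problem locally. Away from $\mathbf C$, use the identity.

Two local solutions $\Psi,\Psi'$ are glued in a chart $\Phi$, with a cutoff $\chi$, by
$$\Phi^{-1}\big(\chi\,\Phi\Psi+(1-\chi)\,\Phi\Psi'\big).\tag{1}$$
The maps $\Phi\Psi$ and $\Phi\Psi'$ send a given point of $M_i$ into the same convex stratum. So (1) is again a solution, and it changes nothing where $\Psi=\Psi'$. Finitely many gluings finish the proof. ∎

## 3. Deformations of the link

Put $d=n-1$, let $\mathbb S$ be the unit sphere, and let $L=\mathbf C\cap\mathbb S$. Constants may now depend on $L$.

The link consists of $d$-dimensional minimal faces. They meet in threes along a manifold $\Sigma$, where the outer conormals satisfy $n_1+n_2+n_3=0$. The faces are smooth up to $\Sigma$ [KNS, Kr]. In class (a) there may also be finitely many *vertices*. Near a vertex, $L$ is the image of $T$ under a $C^{1,\mu}$ diffeomorphism whose differential at $0$ is an isometry. Every statement below about vertices concerns only $d=2$, $N=4$.

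Let $\rho$ be the minimum of $1$ and the distance to the vertices. Rescaled dyadic annuli about a vertex converge to an annulus of $T$ in $C^1$ at a power rate. They are bounded in every $C^k$, because smooth configurations close to a plane or a triple junction satisfy uniform interior estimates [SW]. By interpolation, after decreasing $\mu$, the second fundamental form of $L$ in $\mathbb S$ satisfies
$$|\nabla^kA|\le C_k\,\rho^{\mu-1-k}.\tag{2}$$

Cover $L$ minus its vertices, with bounded overlap, by *Whitney balls* of radius $c\rho$. In each, the rescaled link is a uniformly smooth disc or a union of three uniformly smooth half-discs. Fix $0<\alpha<\min(\mu,\frac12)$. The norm of $C^{k,\alpha}_\gamma$ is the supremum over Whitney balls of $\rho^{-\gamma}$ times the scale-invariant $C^{k,\alpha}$ norm, taken sheet by sheet.

A *field* is an $\mathbb R^N$-valued map $V$ on the faces with $V(x)\perp x$. It is *matched* if its three traces on $\Sigma$ agree. We write $H^1$ and $\mathrm{Lip}$ for the corresponding spaces of matched fields; the Lipschitz norm includes the supremum norm. Put
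$$X=\{V\in\mathrm{Lip}:\nabla V\in C^{0,\alpha}_0\}.$$

Let $\nu$ be the projection onto the normal space of a face in $\mathbb S$. A normal field $u$ is *compatible* if at each point of $\Sigma$ its traces are $u_j=\nu_jV$ for a single vector $V$. These traces determine the component of $V$ orthogonal to $\Sigma$. Near a vertex we use unit normals to write $u$ as a scalar. Compatibility then reads $\pm u_1\pm u_2\pm u_3=0$, exactly as on $T$.

**Lemma 6.** *Consider the form $\int|u'|^2$ on compatible functions on $T\cap\mathbb S^2$. Its eigenvalues $\lambda^2$ with $0\le\lambda\le\frac32$ are $0$ and $1$. The eigenfunctions are the normal components of translations and of infinitesimal rotations, respectively.*

*Proof.* The net is the complete graph on four nodes, with edges of length $l=\arccos(-\frac13)<\frac{2\pi}3$. Rotating normals by $90^\circ$ identifies $u$ with a one-form on this graph. Compatibility says that the outgoing values sum to zero at each node. The natural boundary condition says that the function $v=u'$ is continuous at the nodes.

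For $\lambda=0$ we get the cycle space of the graph, which has dimension three. For $0<\lambda l<\pi$, the function $v$ solves $-v''=\lambda^2v$ and is determined by its values at the nodes. Its outgoing derivatives sum to zero, so
$$\sum_{b\ne a}v(b)=3\cos(\lambda l)\,v(a)\quad\text{for each node }a.$$
The adjacency matrix has eigenvalues $3,-1,-1,-1$. Hence $\lambda=1$, with multiplicity three. Translations and rotations each supply three independent eigenfunctions. ∎

We call a functional *regular* if it has the form
$$\varphi\mapsto\int_L f\cdot\nabla\varphi+g\cdot\varphi,\qquad f\in C^{0,\alpha}_\alpha,\quad \rho^{1-\alpha}g\in L^\infty.\tag{3}$$
Such functionals are bounded on $H^1$. No condition is imposed on $f$ along $\Sigma$, so they can record a failure of the angle condition.

**Lemma 7 (local tangential part).** *There is a linear map $P$ from normal fields to fields such that:*

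1. *$\nu Pu=u$, and $Pu$ is matched when $u$ is compatible.*
2. *$P$ is bounded on $L^2$, on $L^\infty$, on each $C^{1,\alpha}_\gamma$, and on compatible fields in the $H^1$ norm.*
3. *The projection $\Pi=P\nu$ is bounded on $L^2$, $L^\infty$, $H^1$, $\mathrm{Lip}$ and $X$.*
4. *If $\ell$ is regular, then so is $\ell\circ P$.*

*Proof.* On a Whitney ball $B$ with one sheet, put $P_Bu=u$. On a ball with three sheets, parametrize them by maps $\phi_j$ of one half-ball that agree on its flat boundary. On that boundary there is a smooth linear map $\mathcal T(y)$ sending each compatible triple to the vector $V\perp\Sigma$, tangent to $\mathbb S$, with $\nu_jV=u_j$. Extend $\mathcal T$ smoothly to all triples and to the half-ball. Following [GG], put
$$P_Bu(\phi_j(y))=u(\phi_j(y))+\Big[\mathcal T(y)\big(u(\phi_1(y)),u(\phi_2(y)),u(\phi_3(y))\big)\Big]^{\top},$$
where $\top$ denotes projection to the tangent plane at $\phi_j(y)$. With a Whitney partition of unity, $P_1=\sum\chi_BP_B$ satisfies item 1.

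We now correct $P_1$ near each vertex $p$. Let $\mathfrak t$ be the space of Killing fields $K(x)=(x\cdot p)c-(x\cdot c)p$ with $c\perp p$. For large $k$, let $\zeta_k$ be a dyadic partition of unity near $p$, supported in the annuli $L_k=\{2^{-k-1}<\rho<2^{-k-1}\cdot4\}$. Let $K_k(u)\in\mathfrak t$ minimize $\|u-\nu K\|_{L^2(L_k)}$. The normals of $T$ span $\mathbb R^3$, so $|K_k(u)|$ is at most $C$ times the mean of $|u|$ on $L_k$. Define
$$mu=\sum_{p,k}\zeta_kK_k(u),\qquad Pu=mu+P_1(u-\nu\,mu).$$

Item 1 persists, and $P$ has two further properties. First, $P\nu K=K$ near $p$ for $K\in\mathfrak t$. Second, the scale-invariant $L^2$, $L^\infty$, $H^1$, Lipschitz and $C^{1,\alpha}$ norms of $Pu$ on $L_k$ are bounded by those of $u$ on a union $L_k'$ of boundedly many neighbouring annuli. This gives item 2, except for $H^1$.

For $H^1$, use the Poincaré inequality on an annulus of $T$. By Lemma 6, compatible functions with zero gradient come from translations. Together with (2), this gives $K\in\mathfrak t$ with
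$$2^k\|u-\nu K\|+\|\nabla(u-\nu K)\|+\|\nabla K\|\le C\|\nabla u\|+C\|\rho^{\mu-1}u\|,$$
all norms being in $L^2(L_k')$. Since $Pu=K+P(u-\nu K)$ near $p$, the right side bounds $\|\nabla Pu\|_{L^2(L_k)}$. Now sum the squares over $k$. As $\rho^{\mu-1}\in L^q$ for some $q>2$, the two-dimensional Sobolev inequality gives $\|\rho^{\mu-1}u\|_{L^2}\le C\|u\|_{H^1}$. This proves item 2. The same inequality shows that $\nu$ is bounded in the $H^1$ norm.

For $V\in\mathrm{Lip}$ or $X$, choose $K\in\mathfrak t$ with $K(p)=V(p)$. Then $\Pi V=K+\Pi(V-K)$ near $p$, and $V-K=O(\rho)$ in the relevant scale-invariant norm. This proves item 3.

Finally, $\ell\circ P_1$ is regular by the changes of variables $\phi_j\phi_k^{-1}$. The bound on $K_k$ gives $|\ell(Pu-P_1u)|\le C\int\rho^{\alpha-1}|u|$, so the remainder is regular too. ∎

Put $\mathscr H=\Pi H^1$ and $\mathscr G=\mathscr H\cap\mathrm{Lip}$. Matched fields that are smooth up to $\Sigma$ on each face and vanish near the vertices are dense in $H^1$, since points have zero capacity in dimension two. Hence $\mathscr G$ is dense in $\mathscr H$. For a field $V$, set
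$$F_V(x)=\frac{x+V(x)}{|x+V(x)|}.$$

**Lemma 8.** *Let $\psi:L\to\mathbb S$ satisfy $\|\psi-\mathrm{id}\|_{\mathrm{Lip}}\le\varepsilon$, with $\varepsilon$ small. There is $V_\psi\in\mathscr G$ with $F_{V_\psi}(L)=\psi(L)$ and $\|V_\psi\|_{\mathrm{Lip}}\le C\varepsilon$. Moreover, $\|V_\psi-V_{\psi'}\|_\infty\le C\|\psi-\psi'\|_\infty$.*

*Proof.* Choose a metric on the faces that is uniformly smooth and nondegenerate on Whitney balls, induces the given metric on $\Sigma$, and is a product in a collar of $\Sigma$ of width comparable to $\rho$.

Let $\tau\in\mathrm{Lip}$ satisfy $\nu\tau=0$ and $\|\tau\|_{\mathrm{Lip}}\le s$, with $s$ small. Then $\tau$ is tangent to $\Sigma$ along $\Sigma$ and vanishes at the vertices, so $|\tau|\le s\rho$. In the collar, its component across $\Sigma$ is $O(s\operatorname{dist}(\cdot,\Sigma))$. Thus $\mathrm E_\tau(x)=\exp_x\tau(x)$ is well defined on $L$ and preserves each stratum.

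By scaling, $e(x,\xi)=\exp_x\xi-x-\xi$ satisfies
$$|e|\le C|\xi|^2/\rho,\qquad|\partial_\xi e|\le C|\xi|/\rho,\qquad|\partial_xe|\le C|\xi|^2/\rho^2.$$
So $\mathrm E_\tau$ is Lipschitz-close to the identity, and hence injective. Its image in each component of a stratum is open by invariance of domain and closed by compactness. Therefore $\mathrm E_\tau(L)=L$.

For nearby $x,z\in\mathbb S$, the equation $F_V(x)=z$ means $V(x)=z/(z\cdot x)-x$. Hence $\psi\circ\mathrm E_\tau=F_{\tau+R(\tau)}$, where the estimates above give
$$\|R(\tau)\|_{\mathrm{Lip}}\le C(\varepsilon+s^2),\qquad\|R(\tau)-R(\tau')\|_\infty\le C(\varepsilon+s)\|\tau-\tau'\|_\infty.$$
Take $s=C'\varepsilon$ with $C'$ large. The map $\tau\mapsto-(I-\Pi)R(\tau)$ preserves our set of fields $\tau$. It is a contraction in the supremum norm, in which this set is complete. At the fixed point, $V_\psi=\tau+R(\tau)$ satisfies $(I-\Pi)V_\psi=0$. The last assertion holds because $R$ is Lipschitz in $\psi$ for the supremum norm. ∎

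## 4. The Jacobi operator

Let $\mathcal A(V)$ be the area of the map $F_V$. Its integrand is a real analytic function of $(x,T_xL,V,\nabla V)$ for small $V$ and $\nabla V$. Stationarity gives $\mathcal A'(0)=0$. Put $Q=\mathcal A''(0)$. If $V$ and $W$ have Lipschitz norm at most $\varepsilon$, then
$$|\mathcal A'(V)\varphi-\mathcal A'(W)\varphi-Q(V-W,\varphi)|\le C\varepsilon\|V-W\|_{H^1}\|\varphi\|_{H^1}.\tag{4}$$
Rotations of $L$ are stationary, so $Q(K,\cdot)=0$ for every Killing field $K$.

**Lemma 9.** *For $V,W\in H^1$, with $u=\nu V$ and $w=\nu W$,*
$$Q(V,W)=\int_L\Big(\nabla^\perp u\cdot\nabla^\perp w-\langle A\cdot u,A\cdot w\rangle-d\,u\cdot w\Big)+\int_\Sigma\sum_j(V\cdot n_j)\,A_j(n_j,n_j)\cdot w_j.\tag{5}$$
*In particular, $Q(V,W)$ depends only on $u$ and $w$, and*
$$Q(V,V)\ge c\|V\|_{H^1}^2-C\|V\|_{L^2}^2\qquad\text{for }V\in\mathscr H.\tag{6}$$

*Proof.* By (2) and the compact Sobolev and trace embeddings, the terms of (5) without derivatives are compact forms in the $H^1$ norm. So it suffices to prove (5) for piecewise smooth fields vanishing near the vertices.

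The first variation along a velocity $\dot F$ is $-\int H\cdot\dot F+\int_\Sigma(\sum n_j)\cdot\dot F$. Differentiate in the direction $V$, using $H=0$ and $\sum n_j=0$. The derivative of $H$ is the usual Jacobi operator applied to $u$.

The derivative of $n_j$ has component $-n_j\cdot\partial_eV$ along a unit vector $e\in T\Sigma$, and component $-n_j\cdot V$ along $x$. These cancel in the sum over $j$. What remains is
$$\nu_j\partial_{n_j}V=\nabla^\perp_{n_j}u_j+(V\cdot n_j)A_j(n_j,n_j)+A_j(n_j,\tau),$$
where $\tau$ is the component of $V$ tangent to $\Sigma$. The sum $\sum_jA_j(n_j,\tau)$ is the component of $\partial_\tau\sum n_j$ normal to $\Sigma$ in $\mathbb S$, so it vanishes. Integration by parts gives (5).

Compactness of the lower order terms gives (6) with $u$ in place of $V$ on the right. For $V\in\mathscr H$ we have $V=Pu$, so Lemma 7 gives (6). ∎

Choose cutoffs $\chi_p$ with disjoint supports, equal to $1$ near the vertices $p$. Let $\mathfrak a$ be the space of tuples $a=(a_p)$ with $a_p\in\mathfrak{so}(4)$, and put $\hat a(x)=\sum_p\chi_p(x)a_p$. If there are no vertices, $\mathfrak a=0$. Let $X_0=\mathscr H\cap C^{1,\alpha}_{1+\alpha}$.

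**Lemma 10.** *Let $V\in\mathscr H$, and suppose $Q(V,\cdot)$ agrees on $\mathscr H$ with a regular functional $\ell$. Then $V=\Pi(\hat ax)+V_0$ for unique $a\in\mathfrak a$ and $V_0\in X_0$.*

*Proof.* Put $u=\nu V$. For every compatible $w$ of class $H^1$, the right side of (5) equals $\ell(Pw)$, and $\ell\circ P$ is regular.

Near $\Sigma$, use Fermi coordinates to identify the three sheets with a half-ball. Choose an orthonormal frame of the sum of the three normal bundles that is adapted to the subbundle of compatible triples. We obtain a divergence-form system. Its principal part, frozen at a boundary point, is the Laplacian, with Dirichlet conditions on some components and natural conditions on the rest. So the classical $C^{1,\alpha}$ Schauder estimates hold, uniformly on rescaled Whitney balls.

Near a vertex $p$, pull $u$ back to $T$ and put
$$\|u\|_r^2=\int_{T\cap B_r}\big(r^{-2}u^2+|\nabla u|^2\big).$$
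Let $w$ be compatible and vanish on $\partial B_r$. By (2), (5) and the scaled Sobolev and trace inequalities,
$$\Big|\int_{T\cap B_r}\nabla u\cdot\nabla w\Big|\le C\big(r^\mu\|u\|_r+r^{1+\alpha}\big)\|\nabla w\|_{L^2}.$$
Let $h$ be the compatible function that minimizes the Dirichlet integral with the trace of $u$ on $\partial B_r$. Testing with $w=u-h$ gives $\|u-h\|_r\le C(r^\mu\|u\|_r+r^{1+\alpha})$.

By separation of variables and Lemma 6, $h=h_1+h_2$. Here $h_1$ is the normal component of $y\mapsto c+By$, with $B$ skew, and
$$|c|+r|B|\le C\|h\|_r,\qquad\|h_2\|_{\vartheta r}\le C\vartheta^{3/2}\|h\|_r\quad(0<\vartheta<1).$$
Let $K$ be the Killing field of $\mathbb S^3$ with value $c$ and covariant derivative $B$ at $p$. Then $\|\nu K-h_1\|_r\le Cr^\mu(|c|+r|B|)$. Therefore
$$\|u-\nu K\|_{\vartheta r}\le C(\vartheta^{3/2}+\vartheta^{-1}r^\mu)\|u\|_r+C\vartheta^{-1}r^{1+\alpha}.$$

Choose $\vartheta$, and then $r_0$, so that the coefficient of $\|u\|_r$ is at most $\frac12\vartheta^{1+\alpha}$ for $r\le r_0$. The function $u-\nu K$ solves the same equation as $u$, so we can iterate at the radii $r_k=\vartheta^kr_0$. The $k$-th remainder is $O(r_k^{1+\alpha})$. The $k$-th correction has $|c_k|\le Cr_k^{1+\alpha}$ and $|B_k|\le Cr_k^\alpha$. So the corrections sum to a Killing field $a_px$ with $\|u-\nu a_px\|_r\le Cr^{1+\alpha}$.

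The Schauder estimates now give $u-\nu\hat ax\in C^{1,\alpha}_{1+\alpha}$. Applying $P$ gives the decomposition. It is unique because a Killing field whose normal component is $O(\rho^{1+\alpha})$ at a vertex has $c=0$, and then $B=0$. ∎

## 5. The Łojasiewicz–Simon inequality

Let $\mathscr Y$ be the space of restrictions of regular functionals to $\mathscr H$. It is a Banach space with the quotient norm from the pairs $(f,g)$ in (3).

For general $V\in X$, the first variation $\mathcal A'(V)$ need not lie in $\mathscr Y$. We therefore restrict to deformations that move the tangent cone at each vertex rigidly. Since $\nu x=0$, the operator $\Pi$ also acts on $\mathbb R^N$-valued maps. For small $a\in\mathfrak a$, define $Z(a)\in\mathscr H\cap X$ by
$$\Pi\big(e^{-\hat a}(x+Z(a))\big)=0.\tag{7}$$
The operator $Z\mapsto\Pi(e^{-\hat a}Z)$ on $\mathscr H\cap X$ is analytic in $a$ and is the identity at $a=0$. So $Z$ is well defined and analytic, with $Z(0)=0$ and $Z'(0)a=\Pi(\hat ax)$.

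**Lemma 11.** *The map $(a,V)\mapsto\mathcal A'(Z(a)+V)$ is analytic from a neighbourhood of $0$ in $\mathfrak a\times X_0$ to $\mathscr Y$.*

*Proof.* Split the test field with a cutoff. Away from the vertices, the claim holds because the integrand is analytic and $C^{0,\alpha}$ is a Banach algebra.

Near a vertex $p$, rotate by $e^{-a_p}$. The surface is then parametrized by $F=\xi/|\xi|$, where $\xi=e^{-a_p}(x+Z(a)+V)$. Applying $\nu$ to (7) shows that
$$\xi=\kappa x+\tau+e^{-a_p}V,$$
with $\kappa$ scalar and $\tau\in X$ tangential. Since $\tau$ is matched, $\tau(p)=0$. Thus $\tau\in C^{1,\alpha}_1$ near $p$, and $\xi(p)$ is a positive multiple of $p$.

Consider a face at $p$, with index $\sigma$ and a $C^{0,\mu}$ orthonormal frame $e_1,e_2$. Let $\omega_\sigma=e_1\wedge e_2(p)$ and let $\nu_\sigma$ be its normal projection at $p$. The unit tangent bivector $\omega$ of $F$ is an analytic function of $(\xi,\partial_1\xi,\partial_2\xi)$. This function takes the value $\omega_\sigma$ at
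$$\big(\xi(p),\,(I-\nu_\sigma)\partial_1\xi,\,(I-\nu_\sigma)\partial_2\xi\big).$$
The differences between the two sets of arguments are $\xi-\xi(p)$ and
$$\nu_\sigma\partial_i\xi=(\nu_\sigma-\nu)\partial_i\xi+A(e_i,\tau)+\nu e^{-a_p}\partial_iV.$$
By (2), they lie in $C^{0,\alpha}_\alpha$ and depend analytically on $(a,V)$. Multiplication $C^{0,\alpha}_0\times C^{0,\alpha}_\alpha\to C^{0,\alpha}_\alpha$ is bounded. So the integral mean value formula shows that $\omega-\omega_\sigma\in C^{0,\alpha}_\alpha$, analytically in $(a,V)$.

For a matched Lipschitz velocity $\dot F$ supported near $p$, the first variation is
$$\sum_\sigma\int_\sigma\omega\cdot(\partial_1\dot F\wedge\partial_2F+\partial_1F\wedge\partial_2\dot F).$$
If $\omega$ is replaced by $\omega_\sigma$, Stokes' theorem turns this into $\sum_\sigma\omega_\sigma\cdot\int_{\partial\sigma}\dot F\wedge dF$. That sum is zero: $F$ and $\dot F$ are matched, and the three bivectors at an edge of $T$, with their boundary signs, add up to zero.

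We may therefore replace $\omega$ by $\omega-\omega_\sigma$ in the first variation. This puts it in the form (3), with coefficients analytic in $(a,V)$. ∎

**Theorem 12.** *There are $\theta\in(0,\frac12)$ and $\varepsilon,C>0$ with the following property. Let $V\in\mathscr G$ with $\|V\|_{\mathrm{Lip}}\le\varepsilon$, and let $\delta\ge0$ satisfy*
$$|\mathcal A'(V)\varphi|\le\delta\|\varphi\|_{H^1}+\delta^2\|\varphi\|_{\mathrm{Lip}}\qquad\text{for all }\varphi\in\mathscr G.\tag{8}$$
*Then $|\mathcal A(V)-\mathcal A(0)|^{1-\theta}\le C\delta$.*

*Proof.* We use Lyapunov–Schmidt reduction, as in [S1]. By (6), $Q$ has discrete spectrum on $\mathscr H$ relative to the $L^2$ product. Let $\mathscr N$ be its kernel. Let $\pi_0$ and $\pi_-$ be the $L^2$ projections onto $\mathscr N$ and onto the sum of the negative eigenspaces. Both have finite rank. By Lemma 10, $\mathscr N\subset X$.

The form $Q_1=Q+\langle\pi_0\cdot,\cdot\rangle_{L^2}$ defines an isomorphism $\mathscr H\to\mathscr H^*$. Put
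$$\mathcal F(a,V_0)=\mathcal A'(W)+\langle\pi_0W,\cdot\rangle_{L^2},\qquad W=Z(a)+V_0.$$
By Lemma 11, $\mathcal F$ is analytic with values in $\mathscr Y$. Its derivative at $0$ is $(a,V_0)\mapsto Q_1(\Pi(\hat ax)+V_0,\cdot)$. By Lemma 10, this is a bijection $\mathfrak a\times X_0\to\mathscr Y$.

The analytic inverse function theorem gives an analytic family $W_\xi\in\mathscr H\cap X$, for small $\xi\in\mathscr N$, with $W_0=0$ and
$$\mathcal A'(W_\xi)=\langle\xi-\pi_0W_\xi,\cdot\rangle_{L^2}\quad\text{on }\mathscr H.\tag{9}$$
The function $f(\xi)=\mathcal A(W_\xi)$ is analytic. Łojasiewicz's finite-dimensional gradient inequality and (9) give $\theta\in(0,\frac12)$ with
$$|f(\xi)-f(0)|^{1-\theta}\le C|\nabla f(\xi)|\le C|\xi-\pi_0W_\xi|.\tag{10}$$

Now let $V$ satisfy (8). We may assume $\delta\le1$. Put $\xi=\pi_0V$ and $D=V-W_\xi$. Then $\|D\|_{\mathrm{Lip}}\le C\varepsilon$ and $\xi-\pi_0W_\xi=\pi_0D$. By (4) and (9),
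$$|\mathcal A'(V)\varphi-Q_1(D,\varphi)|\le C\varepsilon\|D\|_{H^1}\|\varphi\|_{H^1}.\tag{11}$$

The spectral decomposition gives $Q_1(D,D-2\pi_-D)\ge c\|D\|_{H^1}^2$. Since $\mathscr G$ is dense in $\mathscr H$, this remains true, with a smaller $c$, when $\pi_-$ is replaced by a fixed nearby finite-rank operator $\tilde\pi$ with range in $\mathscr G$. The field $\varphi=D-2\tilde\pi D$ has bounded Lipschitz norm, and $\|\varphi\|_{H^1}\le C\|D\|_{H^1}$. For small $\varepsilon$, (8) and (11) yield
$$\|D\|_{H^1}^2\le C\delta\|D\|_{H^1}+C\delta^2.$$
So $\|D\|_{H^1}\le C\delta$.

By Taylor's formula and (9), $|\mathcal A(V)-f(\xi)|\le C\|D\|_{H^1}^2\le C\delta^2$. By (10), $|f(\xi)-\mathcal A(0)|^{1-\theta}\le C\delta$. The theorem follows. ∎

## 6. Uniqueness of tangent cones

Write $x^\top$ and $x^\perp$ for the components of the position vector tangent and normal to $M$. Fix $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$ and $\int\chi=1$. Define
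$$\Theta(M)=\int_M\chi(\log|x|)\,\frac{|x^\top|^2}{|x|^{n+2}}.$$
For a cone, $\Theta$ is the area of its link. On the annulus $\mathcal O=\{e^{-3}<|x|<e^3\}$ we use the distance
$$\mathbf d(M,M')=\sup\Big\{\Big|\int_Mf-\int_{M'}f\Big|:f\in C^2_c(\mathcal O),\ \|f\|_{C^2}\le1\Big\}.$$

**Proposition 13.** *There is $\varepsilon_0>0$ with the following property. Let $M$ be in the class under consideration, with constants at most $\varepsilon_0$ and $\mathbf d(M,\mathbf C)<\varepsilon_0$. Suppose that for some $\eta\in[0,1]$,*
$$\Big|\int_M\operatorname{div}_M\Xi\Big|\le\eta\operatorname{Lip}\Xi\qquad\text{for all }\Xi\in C^1_c(\mathcal O;\mathbb R^N).\tag{12}$$
*Then*
$$|\Theta(M)-\Theta(\mathbf C)|^{1-\theta}\le C\delta,\qquad\text{where }\ \delta^2=\eta+\int_{M\cap\{1/e<|x|<e\}}|x^\perp|^2.$$

*Proof.* Take the map $\Psi$ of Corollary 5. For $x\in L$ and $|t|\le1$, choose $s$ with $|\Psi^{-1}(sx)|=e^t$, and put $\psi_t(x)=e^{-t}\Psi^{-1}(sx)$. Lemma 8 gives fields $V(t)\in\mathscr G$ such that
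$$(t,x)\mapsto e^tF_{V(t)}(x)$$
is a bi-Lipschitz parametrization of $M\cap\{1/e\le|x|\le e\}$. The Lipschitz norm $\varepsilon$ of $V$ in $(t,x)$ tends to zero with $\varepsilon_0$.

Let $J$ be the Jacobian of $F_{V(t)}$, and let $v$ be the component of $\partial_tF_{V(t)}$ normal to $F_{V(t)}(L)$. The area element of $M$ is $e^{nt}J\sqrt{1+|v|^2}$, and
$$\frac{|x^\perp|^2}{|x|^2}=\frac{|v|^2}{1+|v|^2},\qquad v=\nu\dot V+O(\varepsilon|\dot V|).$$
Since $P$ is bounded on $L^2$, we have $\dot V=P\nu\dot V$ for almost every $t$. Hence
$$\iint|\dot V|^2\le C\iint|v|^2\le C\delta^2.\tag{13}$$
This is where the locality of the tangential part is essential.

By extension and mollification, (12) also holds, up to a constant, for compactly supported Lipschitz vector fields on this part of $M$. Let $\varphi(t,x)$ be a matched Lipschitz field with compact support in $-1<t<1$, and vary $V$ in the direction $e^{-nt}\varphi$.

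The term $J(\sqrt{1+|v|^2}-1)$ has derivative $O(|\dot V|)$ in $\dot V$ and derivative $O(|\dot V|^2)$ in $(V,\nabla V)$. So (12) and (13) give
$$\Big|\int\mathcal A'(V(t))\varphi(t)\,dt\Big|\le C\delta\big(\|\varphi\|_{L^2}+\|\dot\varphi\|_{L^2}\big)+C\delta^2\|\varphi\|_{\mathrm{Lip}},\tag{14}$$
with norms taken on $(-1,1)\times L$.

Put $\overline V=\int\chi V\,dt\in\mathscr G$ and $U=V-\overline V$. Then $\int\chi U\,dt=0$, and $\|U\|_{L^2}\le C\delta$ by (13). Taking $\varphi=\chi U$ in (14) gives
$$\int\chi\,\big(\mathcal A'(V)-\mathcal A'(\overline V)\big)U\,dt\le C\delta^2.$$
By (4) and (6), it follows that
$$\int\chi\,\|U(t)\|_{H^1}^2\,dt\le C\delta^2.\tag{15}$$

Next take $\varphi=\chi(t)\varphi_0(x)$ in (14), with $\varphi_0\in\mathscr G$. Using (4) and (15), we get
$$|\mathcal A'(\overline V)\varphi_0|\le C\delta\|\varphi_0\|_{H^1}+C\delta^2\|\varphi_0\|_{\mathrm{Lip}}.$$
Theorem 12 yields $|\mathcal A(\overline V)-\mathcal A(0)|^{1-\theta}\le C\delta$. Finally, by (13), (15) and Taylor's formula,
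$$\Theta(M)=\iint\frac{\chi J}{\sqrt{1+|v|^2}}=\int\chi\,\mathcal A(V(t))\,dt+O(\delta^2)=\mathcal A(\overline V)+O(\delta^2).$$
Since $\mathcal A(0)=\Theta(\mathbf C)$, this proves the proposition. ∎

### Proof of Theorem 1

The summation argument follows the scheme of [S1], in a discrete form like that of [CM].

Put $M_s=e^sM$, and let $\mathbf C$ be a tangent cone; in case (c), take the one in the hypothesis. Since $\mathbf C$ is a cone, $M_{k_i}\to\mathbf C$ along some integers $k_i\to\infty$. The masses of $M_s$ in $\mathcal O$ are bounded.

For large $s$, $M_s$ satisfies (12) with $\eta=Ce^{-bs}$ for some $b>0$. With bounded mean curvature this holds for $b=1$. For almost minimal sets, normalize $\operatorname{Lip}\Xi=1$ and compare $M_s$ with its images under $\mathrm{id}\pm\sigma\Xi$. This gives $\sigma|\int\operatorname{div}\Xi|\le C\sigma^2+Ce^{-\beta s}$, and we take $\sigma=e^{-\beta s/2}$.

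*Monotonicity.* Let $g(t)=\int_t^{t+1}\chi$. This function is supported in $(-2,1)$, and its integer translates sum to $1$. Put
$$E_k=n\int_{M_k}g(\log|x|)\frac{|x^\perp|^2}{|x|^{n+2}}\ge0.$$
Applying (12) to $\Xi=g(\log|x|)|x|^{-n}x$ gives
$$\Theta(M_k)-\Theta(M_{k+1})=E_k+O(e^{-bk}).\tag{16}$$
Hence $\sum E_k<\infty$ and $\Theta(M_k)$ converges. Because $E_k\to0$ and $M_{k_i}\to\mathbf C$, the limit is $\Theta(\mathbf C)$.

Define
$$S_k=\sum_{j\ge k}(E_j+e^{-bj}),\qquad\delta_k^2=S_{k-2}-S_{k+2}.$$
The quantity $\delta$ in Proposition 13, for $M_k$, is at most $C\delta_k$. By (16),
$$S_{k-2}\le|\Theta(M_k)-\Theta(\mathbf C)|+C\delta_k^2.$$

Call a large integer $k$ *good* if $\mathbf d(M_k,\mathbf C)<\varepsilon_0$. For good $k$, Proposition 13 gives $S_{k-2}^{1-\theta}\le C\delta_k$. By concavity,
$$S_{k-2}^\theta-S_{k+2}^\theta\ge\theta S_{k-2}^{\theta-1}\delta_k^2\ge c\,\delta_k.\tag{17}$$

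*Motion of the rescalings.* For $f\in C^2_c(\mathcal O)$,
$$\frac d{ds}\int_{M_s}f=\int_{M_s}\big(\operatorname{div}_{M_s}(fx)+\nabla f\cdot x^\perp\big).$$
By (12) and the Cauchy–Schwarz inequality,
$$\mathbf d(M_s,M_k)\le C\sum_{|j-k|\le3}\delta_j\qquad\text{for }k\le s\le k+1.\tag{18}$$

Suppose $k_0,\dots,k_1$ are all good. Sum (17) and (18), and bound the six remaining terms $\delta_j$ by $S_{k_0-5}^{1/2}$. We obtain
$$\mathbf d(M_s,M_{k_0})\le CS_{k_0-5}^\theta\qquad\text{for }k_0\le s\le k_1+1.\tag{19}$$

Choose $k_0$ in the sequence $k_i$ so large that $\mathbf d(M_{k_0},\mathbf C)+CS_{k_0-5}^\theta<\varepsilon_0$. By induction, every $k\ge k_0$ is good. Now apply (19) starting from an arbitrary $k\ge k_0$, and compare with the sequence $M_{k_i}$. This gives
$$\mathbf d(M_s,\mathbf C)\le CS_{k-5}^\theta\qquad\text{for all }s\ge k.$$
So $M_s\to\mathbf C$ in $\mathcal O$, and by scaling in every annulus. This proves assertion 1.

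*The diffeomorphism.* Corollary 5 gives maps $\Psi_k\to\mathrm{id}$ in $C^1(\{e^{-2}<|x|<e^2\})$ that carry $M_k$ to $\mathbf C$. Scale them back. Glue consecutive maps across thin shells by (1), using dilates of one finite family of charts.

The result is a $C^1$ map $\Psi$ on a punctured ball, with $M=\Psi^{-1}(\mathbf C)$ there. It satisfies $\Psi(x)-x=o(|x|)$ and $D\Psi(x)\to I$ as $x\to0$. So it extends to a $C^1$ diffeomorphism near $0$. This proves assertion 2.

*The rate.* The inequality $S_{k-2}-S_{k+2}\ge cS_{k-2}^{2-2\theta}$ implies
$$S_{k+2}^{2\theta-1}-S_{k-2}^{2\theta-1}\ge c'>0.$$
Hence $S_k\le Ck^{-1/(1-2\theta)}$ and $\mathbf d(M_s,\mathbf C)\le Cs^{-\theta/(1-2\theta)}$.

Suppose a point of norm one in either $M_s$ or $\mathbf C$ has distance at least $h\le\frac12$ from the other. A bump function and the lower density bound give $h^{n+2}\le C\,\mathbf d(M_s,\mathbf C)$. This proves assertion 3. ∎

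### Proof of Theorem 2

For an entire minimal set, (12) and (16) hold without error terms, and $\Theta(M_k)$ is bounded by Ahlfors regularity. Let $\mathbf C$ be a blow-down. Then
$$\Theta(\mathbf C)-\Theta(M_k)=\sum_{j<k}E_j.$$
Proposition 13 bounds the absolute value of the left side. So the argument (17)–(19) applies as $k\to-\infty$, with these sums in place of $S_k$. Thus $\mathbf C$ is the only blow-down.

If there were infinitely many densities, compactness would give minimal cones $\mathbf C_i$ with distinct densities converging to a minimal cone $\mathbf C$. Proposition 13 applies to $\mathbf C_i$ with $\delta=0$. It gives $\Theta(\mathbf C_i)=\Theta(\mathbf C)$ for large $i$, a contradiction. ∎
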